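\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}\newcommand{\cY}{\mathcal Y}
\newcommand{\fp}{\mathfrak p}\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\Sh}{\mathrm{Sh}}\newcommand{\cSh}{\mathcal Sh}\newcommand{\gSh}{\overline{Sh}}
\newcommand{\rH}{\mathrm H}\newcommand{\Ch}{\mathrm{Ch}}\newcommand{\GL}{\mathrm{GL}}
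\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\Frob}{\mathrm{Frob}}\newcommand{\sF}{\mathsf F}
\newcommand{\pr}{\mathrm{pr}}\newcommand{\gr}{\mathrm{gr}}\newcommand{\len}{\mathrm{len}}
\newcommand{\ov}{\overline}

\title[Arithmetic level raising without banality]{Arithmetic level raising for unitary Shimura varieties mod $p$ without banality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a totally real field and $E_0$ an imaginary quadratic field in which $p$ splits. We consider the good reduction at $p$ of a unitary Shimura variety for $E_0F$ with signatures $(1,n-1)$ and $(n-1,1)$. We prove the arithmetic level raising theorem for the higher Chow group of its basic locus, for every $n\geq2$, every prime $\ell\neq p$, and integral coefficients. We assume that the residual representation is irreducible, that the localized cohomology lies in the middle degree, and that the residual Frobenius is regular. The Frobenius need not be semisimple, and $\ell$ need not be banal. For $F$ quadratic, $n\leq3$ and $\ell\nmid p^{2n-2}-1$, no condition on the Frobenius is needed. The theorem follows from an Ihara lemma and an unconditional identity of finite correspondences away from the basic locus.
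\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Cycles in the basic locus of a Shimura variety record congruences between automorphic forms. An arithmetic level raising theorem says that these cycles exhaust a certain Galois cohomology group. Such theorems go back to Ribet \cite{Rib90}, and they underlie the work of \cite{LT20,LTXZZ} on the Bloch--Kato conjecture. Zhou \cite{Zho23} found that in even dimension the right source is a higher Chow group.

Tao \cite{Tao24} studied the group $G(U(1,n-1)\times U(n-1,1))$ over a real quadratic field in which $p$ is inert. He proved the surjectivity of the level raising map modulo $\ell$ for $n=2,3$ and conjectured it for all $n$. His sequel \cite{Tao26} treats all $n$ and general totally real fields, using Zhu's categorical local Langlands correspondence \cite{Zhu25} and Yang's Ihara lemma \cite{Yan25}. It assumes that $\ell$ is banal and that the Satake parameters are distinct modulo $\ell$. Unless the local degree is at least $4$, it also imposes a condition on each Galois constituent of the cohomology. For irreducible residual representations we remove the first and third assumptions, weaken the second, and work integrally.

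We now state the results. Let $F$ be totally real, let $E_0$ be imaginary quadratic, and put $E=E_0F$. Let $p$ be unramified in $F$ and split in $E_0$, and fix $\CC\simeq\ov\QQ_p$. Let $\tau_1\neq\tau_2$ be embeddings $E\to\CC$ inducing the same $p$-adic place $\fp$, with residue field $\FF_q$, $q=p^f$. Put $E'=\tau_1(E)\tau_2(E)$. The setting of \cite{Tao24} is the case $[F:\QQ]=2$, where $q=p^2$.

Let $n\geq2$ and $d=2n-2$. Let $\Sh_{1,n-1}$ be the special fiber over $\FF_q$ of the Shimura variety of level $K$ with signature $(1,n-1)$ at $\tau_1$, signature $(n-1,1)$ at $\tau_2$, and definite elsewhere (Section~\ref{S:Sh}). It is smooth and projective of dimension $d$. Frobenius permutes the components of its basic locus through a central Hecke operator $\zeta$ of finite order. Let $X$ be the form of $\Sh_{1,n-1}$ over $\FF_q$ whose Frobenius endomorphism $\Fr$ is the usual one composed with $\zeta^{-1}$. Let $Z\subseteq X$ be the basic locus. For quadratic $F$ this is the supersingular locus.

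Let $\ell\neq p$, and let $\cO$ be a sufficiently large $\ell$-adic integer ring, with maximal ideal $\lambda$ and residue field $k$. Let $\fm$ be a Hecke maximal ideal in the support of $\rH^d(\ov X,\cO[1/\ell])$, and let $\bar\rho:\Gamma_E\to\GL_n(k)$ be its Galois representation.

\begin{hypothesis}\label{hyp}
\leavevmode
\begin{enumerate}
\item For every open subgroup $K'_\ell\subseteq K_\ell$ and every $i\neq d$, we have $\rH^i(\gSh(K^\ell K'_\ell),k)_\fm=0$.
\item The restrictions of $\bar\rho$ to $\Gamma_{E'}$ along $\tau_1$ and along $\tau_2$ are absolutely irreducible.
\item Whenever $(T-\alpha)(T-q\alpha)$ divides the characteristic polynomial of $\bar\rho(\Frob_\fp)$, the eigenspaces of $\bar\rho(\Frob_\fp)$ for $\alpha$ and for $q\alpha$ are one-dimensional.
\end{enumerate}
\end{hypothesis}

Condition (1) holds for generic $\fm$ \cite{CS17,YZ25}, which is the assumption of \cite{Tao26}. If $K_\ell$ is pro-$\ell$, it follows by d\'evissage from the case $K'_\ell=K_\ell$. If $F/\QQ$ is Galois, (2) just says that $\fm$ is non-Eisenstein. Condition (3) holds if $\bar\rho(\Frob_\fp)$ is regular, that is, has one Jordan block for each eigenvalue. For example, it allows $q\equiv1\pmod\ell$ with all Satake parameters equal.

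Let $\Lambda$ be $\cO$ or $\cO/\lambda^m$. Under (1), the cycle class map and the Hochschild--Serre sequence give the level raising map
\begin{equation}\label{LR}
\Ch^1(Z,1,\Lambda)_\fm\longrightarrow\rH^{2n-1}(X,\Lambda(n))_\fm=\rH^1\big(\FF_q,\rH^{2n-2}(\ov X,\Lambda(n))_\fm\big).
\end{equation}

\begin{theorem}\label{main}
Let $n\geq2$ and $\ell\neq p$. Assume Hypothesis~\ref{hyp}(1) and (2), and one of the following:
\begin{enumerate}
\item[(a)] Hypothesis~\ref{hyp}(3) holds;
\item[(b)] $[F:\QQ]=2$, $n\leq3$ and $\ell\nmid p^{2n-2}-1$.
\end{enumerate}
Then \eqref{LR} is surjective for $\Lambda=\cO$ and for every $\Lambda=\cO/\lambda^m$. If $\zeta$ acts trivially on $\rH^d(\ov X,k)_\fm$, the same holds with $\Sh_{1,n-1}$ in place of $X$.
\end{theorem}

Case (a) proves \cite[Conjecture 1.10]{Tao24} for all $n$, provided that its vanishing hypothesis is taken in the form (1), and its hypothesis on the center in the form of a trivial action, as in \cite{Tao26}. Its conditions on $\ell$, on automorphic multiplicities and on ratios of Satake parameters are not needed. With the same proviso, case (b) removes every condition on the Satake parameters from \cite[Theorem 1.11]{Tao24}. The tensor product of the two representations in (2) may be reducible. On the other hand, \cite{Tao26} covers some reducible $\bar\rho$, which we do not.

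The theorem has two ingredients. Let $K^1_\fp\subseteq\GL_n(\ZZ_q)$ be the parahoric subgroup of type $(1,n-1)$. In Section~\ref{S:Sh} we define degeneracy correspondences $e_0,\dots,e_{n-1}$ from level $K^1_\fp$ to level $K$.

\begin{theorem}[Ihara lemma]\label{ihara}
Under the assumptions of Theorem~\ref{main}, the map
\[
\psi=(e_{0*},\dots,e_{n-1,*}):\rH^d(\gSh(K^1_\fp),\cO)_\fm\longrightarrow\rH^d(\gSh,\cO)_\fm^{\oplus n}
\]
is surjective.
\end{theorem}

\begin{theorem}\label{reduction}
Let $n\geq2$ and $\ell\neq p$ be arbitrary. Suppose that $\xi\in\rH^d(\gSh(K^1_\fp),\cO(n))$ satisfies $e_{i*}\xi=0$ for $1\leq i\leq n-1$. Then the class of $e_{0*}\xi$ in $\rH^1(\FF_q,\rH^d(\ov X,\cO(n)))\subseteq\rH^{2n-1}(X,\cO(n))$ comes from $\Ch^1(Z,1,\cO)$.
\end{theorem}

We expect Hypothesis~\ref{hyp}(3) to be unnecessary for all $n$ and $\ell$, but we do not prove this. By Theorem~\ref{reduction}, only the Ihara lemma is missing.

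The proofs use neither a weight spectral sequence nor the categorical correspondence. On $U=X-Z$ the Hecke correspondences at $\fp$ are finite, so identities between them can be checked at $\mu$-ordinary points. This is the method used for congruence relations in \cite{Wed00,Moo04,BW06}. We show that a combination of the $e_i$ is divisible by $\Fr-q^{n-2}$ as a finite correspondence. Theorem~\ref{reduction} follows at once.

The quotient is a correspondence $\Theta$ that produces classes at level $K^1_\fp$ whose images under $\psi$ can be computed. To show that these images generate, we use partial Frobenius morphisms at auxiliary split primes, in the spirit of \cite{NS16,Nek18,Lee22}. A limit multiplicity argument reduces their identification to automorphic forms with Satake parameters in general position. Playing a constraint on Frobenius against irreducibility is the idea of Mazur's principle. It is applied to Ihara's lemma in \cite{Boy19,Tao26}.

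Section~\ref{S:Sh} sets up the Shimura varieties and Hecke operators. Section~\ref{S:strata} treats the Newton strata and Section~\ref{S:chow} the higher Chow group. In Section~\ref{S:geom} we construct $\Theta$. We prove Theorem~\ref{ihara} in Section~\ref{S:ihara}, and Theorems~\ref{reduction} and~\ref{main} in Section~\ref{S:alr}.

\subsection*{Notation and conventions}
\begin{itemize}
\item Cohomology is \'etale, $\Gamma_E$ is the absolute Galois group of $E$, and $\Frob$ is a geometric Frobenius element.
\item $\cSh$ is the integral model and $Sh$ its generic fiber. An overline marks a geometric fiber. We identify $\rH^d(\gSh)$ with $\rH^d(\ov X)$, and write $j_!:\rH^d_c(\ov U)\to\rH^d(\ov X)$.
\item $H=\rH^d(\gSh,\cO)_\fm$, $R=\ZZ_{(\ell)}$ and $W=W(\ov\FF_p)$. The length of a module is written $\len$.
\end{itemize}

\section{Unitary Shimura varieties}\label{S:Sh}

\subsection{Shimura data and integral models}
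Let $D$ be a central division algebra of degree $n$ over $E$, split above $p$, with a positive involution of the second kind. Let $G$ be the associated unitary similitude group over $\QQ$ with the signatures above. Let $K=\prod_rK_r$ be a neat level with $K_p$ hyperspecial.

By \cite{Kot92a} there is a smooth projective $\ZZ_q$-scheme $\cSh$ parametrizing abelian schemes $A$ with an action of an order $\cO_D$, a prime-to-$p$ polarization and a $K^p$-level structure. Its generic fiber is defined over $E'$ and is a finite union of copies of the canonical model. Among the embeddings that agree with $\tau_1$ on $E_0$, the reduced Lie algebra of $A$ has rank $n-1$ at $\tau_1$, rank $1$ at $\tau_2$, and rank $0$ at the others.

The automorphism $\zeta$ sends $A$ to $A/C$. Here $C\subseteq A[q]$ is the maximal isotropic subgroup whose part above the place $\fp|_{E_0}$ is $A[\fp]$. It is the Hecke operator of a central element of $G(\QQ_p)$. For quadratic $F$ we have $C=A[p]$.

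\subsection{Hecke action}
Fix a finite set $\Sigma^+$ of primes containing $p$, $\ell$ and all primes at which the data are ramified. Let $\TT$ be the commutative $\cO$-algebra generated by $\zeta$ and the spherical Hecke algebras of $G$ outside $\Sigma^+$. The ideal $\fm$ is a maximal ideal of $\TT$.

Call a place $v$ of $E$ \emph{good} if $v\in\{\fp,\bar\fp\}$, or if $v$ lies over a prime $r\notin\Sigma^+$ that splits in $E_0$. By Morita equivalence $A[v^\infty]=\cG_v^n$, where $\cG_v$ has $\cO_{E_v}$-height $n$. A \emph{$v$-modification} is a quasi-isogeny between two points of the moduli problem that respects all structures and is an isomorphism away from $v$ and $\bar v$. In characteristic zero, the $v$-modifications of a geometric point correspond to the lattices $L$ in the rational Tate module of $\cG_v$. We write $[L]$ for the resulting point.

We view a Hecke operator $\theta$ as a rule sending a point to a formal sum of points. It acts on cohomology by pullback $\theta^*$. We put $\theta_*=(\theta^t)^*$, where $\theta^t$ is the transpose; this is the adjoint of $\theta^*$ under Poincar\'e duality.

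Let $\varpi$ be a uniformizer at $v$, let $q_v$ be the norm of $v$, and put $\mu_i=(-1)^iq_v^{i(i-1)/2}$. For $L\subseteq L'\subseteq\varpi^{-1}L$ define
\[
\langle L,L'\rangle(T)=\sum_{L\subseteq M\subseteq L'}\mu_{\len(M/L)}\,T^{\len(L'/M)}\,[M].
\]
The Hecke polynomial $\chi_v(T)$ is the operator $[L]\mapsto\langle L,\varpi^{-1}L\rangle(T)$. Its coefficients lie in the spherical Hecke algebra $\cH_v$ of $\GL_n(E_v)$ over $R$. We write $\cG,\cH,\chi$ for $\cG_\fp,\cH_\fp,\chi_\fp$.

\begin{lemma}\label{graded}
Fix an increasing filtration of the ambient space. Put $m_a=\len(\gr_aL'/\gr_aL)$ and $n_a=m_1+\dots+m_{a-1}$. Then $[M]\mapsto\bigotimes_a[\gr_aM]$ sends $\langle L,L'\rangle(T)$ to
\[
\bigotimes_a\ q_v^{n_am_a}\,\langle\gr_aL,\gr_aL'\rangle(q_v^{-n_a}T).
\]
\end{lemma}
\begin{proof}
By induction we may assume there are two steps. The number of subspaces of $L'/L$ with prescribed graded pieces, of dimensions $i_1$ and $i_2$, is $q_v^{i_2(m_1-i_1)}$. Also $\mu_{i_1+i_2}\,q_v^{i_2(m_1-i_1)}=\mu_{i_1}\mu_{i_2}\,q_v^{i_2m_1}$.
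\end{proof}

Now take $v=\fp$. Points of $Sh(K^1_\fp)$ are given by pairs $[L_0,L_1]$ with $L_0\subset L_1$ of colength one. For $0\leq i\leq n-1$ put
\[
e_i[L_0,L_1]=\sum_{pL_1\subseteq L\subseteq L_0,\ \len(L_0/L)=i}[L],\qquad \Psi(T)=\sum_{i=0}^{n-1}\mu_i\,T^{n-1-i}\,e_i^t .
\]
Thus $e_0$ is the projection $\pr:[L_0,L_1]\mapsto[L_0]$, and $\Psi(T)[L]$ is a sum over chains $L\subseteq L_0\subset L_1\subseteq p^{-1}L$. Let $u$ send $[L_0,L_1]$ to the sum of the pairs $[L_1,L_2]$ with $pL_2\not\subseteq L_0$.

\begin{lemma}\label{hecke}
We have
\[
\pr\circ\Psi(T)=\frac{\chi(qT)-\chi(T)}{(q-1)T},\qquad u\circ\Psi(T)=T\,\Psi(T)-\pr^t\circ\chi(T).
\]
\end{lemma}
\begin{proof}
If $\len(L_0/L)=i$, there are $(q^{n-i}-1)/(q-1)$ choices of $L_1\subseteq p^{-1}L$. This gives the first identity.

Apply both sides of the second identity to $[L]$. Only pairs $[M_0,M_1]$ with $L\subseteq M_0\subseteq p^{-1}L$ occur. Put $i=\len(M_0/L)$. If $pM_1\subseteq L$, the coefficient of the pair is $0$ on both sides. Otherwise $pM_1$ spans a line in $M_0/L$, and $q^{i-1}$ hyperplanes do not contain this line. The coefficient on the left is then $q^{i-1}\mu_{i-1}T^{n-i}=-\mu_iT^{n-i}$, as on the right.
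\end{proof}

\subsection{$\ell$-adic cohomology}
Let $K'=K^\ell K'_\ell\subseteq K$. The algebra $\TT\otimes\cH$ acts semisimply on $\rH^*(\gSh(K'),\ov\QQ_\ell)$. For an eigensystem $\pi$ occurring there, we use the following standard facts; compare \cite[Section 2]{HTX17}.
\begin{enumerate}
\item[(R1)] There is a semisimple $\rho_\pi:\Gamma_E\to\GL_n(\ov\QQ_\ell)$ with $\rho_\pi^{\mathtt c}\simeq\rho_\pi^\vee(1-n)$. At each good place $v$ it is unramified, and $\rho_\pi(\Frob_v)$ has characteristic polynomial $\pi(\chi_v)$ \cite{CL99,HT01,CH13}.
\item[(R2)] Let $\rho'_\pi$ and $\rho''_\pi$ be the restrictions of $\rho_\pi$ to $\Gamma_{E'}$ along $\tau_2$ and $\bar\tau_1$. If $\pi$ occurs only in degree $d$, its eigenspace has the same semisimplification as a multiple of $\rho'_\pi\otimes\rho''_\pi\otimes\eta_\pi$, for a character $\eta_\pi$. This is \cite[Theorem 1]{Kot92b} together with the Chebotarev density theorem.
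\end{enumerate}
For $\pi$ belonging to $\fm$, the semisimplified reduction of $\rho_\pi$ is $\bar\rho$. Hence $H$ is supported at a single maximal ideal $\fn$ of $\cO\otimes\cH$ when it is torsion-free. Modulo $\fn$, the polynomial $\chi$ becomes the characteristic polynomial $\bar\chi$ of $\bar\rho(\Frob_\fp)$. We assume that $k$ contains its roots.

\section{Dieudonn\'e modules and the Newton stratification}\label{S:strata}

Let $x$ be a geometric point of $X$, and let $M=\bigoplus_\tau M_\tau$ be the contravariant Dieudonn\'e module of $\cG_x$. The cokernel of $\sF:M_{\sigma^{-1}\tau}\to M_\tau$ is killed by $p$. Its length is $n-1$ at $\tau_1$, $1$ at $\tau_2$ and $0$ elsewhere. On $M_{\tau_2}[1/p]$ put
\[
\Phi=p\,\sF^{-f},\qquad\Lambda_1=M_{\tau_2},\qquad\Lambda_0=\sF M_{\sigma^{-1}\tau_2}.
\]
These two lattices determine $M$. Hence the $\fp$-modifications of $x$ correspond to the pairs of lattices satisfying
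\begin{equation}\label{pairs}
\Lambda_0\subset\Lambda_1\supset\Phi\Lambda_0,\qquad\text{both of colength one.}
\end{equation}
The endomorphism $\Fr$ acts on such pairs by $\Phi^{-1}$. The point $x$ is basic exactly when $\Phi$ is isoclinic of slope $0$.

Let $\cU$ be the complement of $\ov Z$ in $\cSh_W$. It contains the whole generic fiber. Let $\mathrm{Isog}_m$ be the scheme of $\fp$-modifications $\phi$ between two points of $\cU$ such that $p^m\phi$ and $p^m\phi^{-1}$ are isogenies.

\begin{proposition}\label{finite}
Both projections $\mathrm{Isog}_m\to\cU$ are finite.
\end{proposition}
\begin{proof}
They are proper, since this holds over $\cSh_W$ and modifications preserve the basic locus. Their fibers in characteristic zero are finite.

Suppose that $\Phi$ is not isoclinic, and let $\Lambda$ be either lattice in \eqref{pairs}. The relative position of $\Lambda$ and $\Phi\Lambda$ is $(-1,0,\dots,0,1)$. The Newton polygon lies above this polygon and has integral break points. So the negative slopes add up to $-1$, the positive slopes add up to $1$, and the break points lie on the Hodge polygon.

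The Hodge--Newton decomposition \cite[Theorem 1.6.1]{Kat79} gives $\Lambda=\Lambda^-\oplus\Lambda^0\oplus\Lambda^+$ according to the sign of the slope. Here $\Phi\Lambda^0=\Lambda^0$, and $\Phi^{\pm1}\Lambda^\pm\subset\Lambda^\pm$ has colength one. Thus $\Lambda^0$ comes from a $\ZZ_q$-lattice, and $\Lambda^\pm$ is unique up to a power of $\Phi$. Only finitely many such $\Lambda$ lie between two given lattices.
\end{proof}

For quadratic $F$, the next result is contained in \cite[Section 4]{HTX17}.

\begin{proposition}\label{basic}
The scheme $\ov Z$ has pure dimension $n-1$, and $\Fr$ preserves each irreducible component. Consequently $(\Fr^*-q^{n-1})\rH^d(\ov X,\cO)\subseteq j_!\rH^d_c(\ov U,\cO)$.
\end{proposition}
\begin{proof}
Let $\Phi$ have slope $0$, and take a pair \eqref{pairs}. While $\Phi\Lambda_i\neq\Lambda_i$, put $\Lambda_{i+1}=\Lambda_i+\Phi\Lambda_i$. By induction, consecutive lattices satisfy \eqref{pairs}, and $\Phi\Lambda_{i-1}=\Lambda_i\cap\Phi\Lambda_i$. The chain ends at a $\Phi$-stable lattice $\Lambda$. The last equality and descending induction give $p\Lambda\subseteq\Lambda_0$.

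By Dieudonn\'e theory over perfect rings, $\ov Z$ is therefore covered by the images of the perfections of the varieties
\[
Z_{\Lambda,a}=\{P_0\subset P_1\subseteq\Lambda/p\Lambda\ :\ \Phi P_0\subset P_1,\ \dim P_1=\dim P_0+1=a\}.
\]
The maps to $\ov Z$ have finite fibers, because there are only finitely many polarized isogenies of given degree between two polarized abelian varieties. Their images are $\Fr$-stable.

It remains to see that $Z_{\Lambda,a}$ is irreducible of dimension $n-1$. It is cut out by $P'_0=\Phi P_0$ in the variety of triples $P_0\subset P_1\supset P'_0$, so each component has dimension at least $n-1$. Continue the chain $P_0\subset P_1$ upwards as above, and downwards by $\Phi P_{i-1}=P_i\cap\Phi P_i$. Its two ends define a rational subquotient $V$ of $\Lambda/p\Lambda$. The chain is determined by its ends and its first step, which is a line in $V$ lying in no rational hyperplane. This stratifies $Z_{\Lambda,a}$ by Drinfeld spaces of dimension $\dim V-1$, up to universal homeomorphism. Only one stratum has dimension $n-1$.

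It follows that $\Fr^*=q^{n-1}$ on $\rH^d(\ov Z,\cO)$, which gives the last assertion.
\end{proof}

A point is $\mu$-ordinary if $\Phi$ has slopes $(-1,0^{n-2},1)$. These points form a dense open subset of $U$ \cite{Wed99}. For $n=2$ it is all of $U$.

\begin{proposition}\label{ordinary}
Let $x\in U(\ov\FF_p)$ be $\mu$-ordinary, and choose a lift of $x$ to a finite extension of $W$. The rational Tate module of the lift of $\cG_x$ has a filtration with graded pieces of dimensions $1,n-2,1$, with the following properties.
\begin{enumerate}
\item The $\fp$-modifications of $x$ correspond to triples of lattices in the graded pieces.
\item The reduction of $[L]$ is $(\gr_1L,\gr_2L,\gr_3L)$.
\item $\Fr$ multiplies the three lattices by $p^{-1}$, $1$ and $p$.
\end{enumerate}
\end{proposition}
\begin{proof}
By the Hodge--Newton decomposition, $\cG_x=\cG_1\times\cG_2\times\cG_3$. Each factor is a power of a group of $\ZZ_q$-height one. Their Lie algebras are supported at $\{\tau_1,\tau_2\}$, $\{\tau_1\}$ and $\emptyset$. By Grothendieck--Messing theory each $\cG_a$ has a unique lift, to which all its endomorphisms extend. The slope filtration lifts to every deformation \cite[Proposition 2.1.9]{Moo04}, and this defines the filtration of the Tate module.

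A modification of $x$ is again $\mu$-ordinary. So it is given by self-quasi-isogenies of the $\cG_a$ modulo automorphisms, which is (1). A modification of the lift respects the lifted filtrations, because there are no nonzero maps between different slopes. This gives (2). The kernel of the $q$-Frobenius of $\cG_x$ is $\cG_1[p^2]\times\cG_2[p]$, and composing with $\zeta^{-1}$ gives (3).
\end{proof}

\section{Description of the higher Chow group}\label{S:chow}

The following is well known for finite coefficients; it is also used in \cite{Tao26}.

\begin{proposition}\label{chow}
For $\Lambda=\cO$ or $\cO/\lambda^m$, the cycle class map $\Ch^1(Z,1,\Lambda)\to\rH^{2n-1}_Z(X,\Lambda(n))$ is bijective. The same holds for $\Sh_{1,n-1}$.
\end{proposition}
\begin{proof}
Compare the coniveau spectral sequences with supports in $Z$ for higher Chow groups \cite{Blo94} and for \'etale cohomology, with coefficients $\ZZ/\ell^m$. As $Z$ has codimension $n-1$, both give in degree $2n-1$ the group
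\[
\ker\Big(\bigoplus_{\dim x=n-1}\kappa(x)^\times/\ell^m\xrightarrow{\ \mathrm{div}\ }\bigoplus_{\dim x=n-2}\ZZ/\ell^m\Big),
\]
where $x$ runs over points of $Z$. This proves the claim for finite coefficients.

The groups $\Ch^1(Z,1)$ and $\Ch^1(Z)$ are finitely generated, since unit groups and divisor class groups of normal varieties over finite fields are. Hence $\varprojlim_m\Ch^1(Z,1,\ZZ/\ell^m)=\Ch^1(Z,1)\otimes\ZZ_\ell$.
\end{proof}

\section{Geometry of $\Sh_{1,n-1}(K^1_\fp)$ away from the basic locus}\label{S:geom}

\subsection{Finite correspondences}
We use the weighted morphisms of \cite[XVII, 6.2]{SGA4}. Let $S$ and $S'$ be separated of finite type over $\ov\FF_p$ or over $W$. A \emph{finite correspondence} $\theta:S\rightsquigarrow S'$ is a closed subscheme $C\subseteq S\times S'$, with finite projections $g:C\to S$ and $g':C\to S'$, together with a map of \'etale sheaves $g_*R\to R$. Enlarging $C$ does not change $\theta$.

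The stalk of this map at a geometric point $s$ is an $R$-linear combination $\theta(s)$ of points of $S'$. Correspondences are added and composed as these rules are. They have the following properties.
\begin{enumerate}
\item[(F1)] Over $W$, if $\tilde s$ specializes to $s$, then $\theta(s)$ is the reduction of $\theta(\tilde s)$.
\item[(F2)] Over $\ov\FF_p$, two correspondences that agree at the closed points of a dense open subset are equal. Indeed, sections of the constant sheaf have open support.
\item[(F3)] If $S$ is normal, a map $g_*R\to R$ given on a dense open $\iota:S^\circ\to S$ extends uniquely to $S$, because $\iota_*R=R$.
\item[(F4)] There is a functorial map $\theta^*:\rH^i_c(S',\Lambda)\to\rH^i_c(C,\Lambda)=\rH^i_c(S,g_*\Lambda)\to\rH^i_c(S,\Lambda)$, for $\ell$-primary torsion or $\ell$-adic $\Lambda$. Over $W$ the same formula defines a map of the compactly supported direct images on $\mathrm{Spec}\,W$. So $\theta^*$ commutes with the specialization maps $\mathrm{sp}$ from the special to the geometric generic fiber.
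\end{enumerate}
For $\cU$ we have $\mathrm{sp}=j_!$.

Let $\pr:\cY\to\cU$ be the normalization of $\cU$ in $Sh(K^1_\fp)$, and let $\ov Y$ be its special fiber. Each component of $\ov Y$ dominates a component of $\ov U$. By Proposition~\ref{finite}, the universal isogeny extends to $\cY$. By the same proposition and (F3), the $e_i$, their transposes and the elements of $\cH$ extend to finite correspondences between $\cY$ and $\cU$, or on $\cU$. We use the same letters for their special fibers.

\subsection{Partial Frobenius at $\fp$}
Let $\cB$ be the spherical Hecke algebra of $(\GL_1\times\GL_{n-2}\times\GL_1)(\QQ_q)$ over $R$. It is commutative, and it acts on formal sums of $\mu$-ordinary points by Proposition~\ref{ordinary}(1).

The slope filtration exists in families on the $\mu$-ordinary locus. So the relative position of the graded lattices is a constructible function on the $\mu$-ordinary part of $\mathrm{Isog}_m$. Each $b\in\cB$ therefore defines a map $g_*R\to R$ on a dense open subset of $\ov U$. By (F3) and (F2), we obtain an action of $\cB$ on $\ov U$ by finite correspondences. It commutes with prime-to-$p$ Hecke operators and with changes of the prime-to-$p$ level.

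Let $z\in\cB$ multiply the first lattice by $p^{-1}$. Let $t\in\cB$ do the same to the third lattice, and put $z'=q^{n-1}t$. Lemma~\ref{graded} and Proposition~\ref{ordinary} give
\begin{equation}\label{factor}
\chi(T)=(T-z)\,\chi_0(T)\,(T-z'),\qquad\Fr=zt^{-1}=q^{n-1}z/z'.
\end{equation}
Here $q^{2-n}\chi_0(qT)$ is the Hecke polynomial of $\GL_{n-2}$.

\begin{proposition}\label{theta}
There are a finite correspondence $\Theta:\ov Y\rightsquigarrow\ov U$ and a unit $\epsilon\in\cB$ such that
\begin{align}
\sum_{i=0}^{n-1}\mu_{n-1-i}\,z^i\circ e_i&=\epsilon\circ(\Fr-q^{n-2})\circ\Theta,\label{thetaA}\\
\Theta\circ\Psi(T)&=\chi_0(qz)\,\frac{\chi(T)}{T-z}.\label{thetaB}
\end{align}
\end{proposition}
\begin{proof}
A $\mu$-ordinary closed point $y\in\ov Y$ is the reduction of some $[L_0,L_1]$. Call $y$ \emph{canonical} if $\gr_1L_0\neq\gr_1L_1$. This says that the universal isogeny has positive height on $\cG_1$, so it is an open and closed condition on the $\mu$-ordinary locus. At $\mu$-ordinary points put
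\[
\Theta(y)=\chi_0(qz)(\pr\,y)\ \text{ if $y$ is canonical},\qquad\Theta(y)=0\ \text{ otherwise}.
\]

The left side of \eqref{thetaA} at $y$ is the reduction of $\langle pL_1,L_0\rangle(T)$, evaluated at $T=z$. We compute it by Lemma~\ref{graded}. If $y$ is not canonical, then $m_1=1$. The first factor is $T-z$, and the value is $0$. If $y$ is canonical, then $(m_1,m_2,m_3)=(0,n-2,1)$, and the value is
\[
q^{2-n}\chi_0(qz)\,(z-q^{n-2}t)\,[\gr(pL_1)].
\]
Now $z-q^{n-2}t=t(\Fr-q^{n-2})$, and $[\gr(pL_1)]$ is obtained from $[\gr L_0]$ by a fixed unit of $\cB$. So \eqref{thetaA} holds on a dense open subset.

We next extend $\Theta$ to $\ov Y$. For $n=2$ every point is $\mu$-ordinary and there is nothing to do. Let $n\geq3$, and let $\nu:\widetilde Y\to\ov Y$ be the normalization. On each component of $\widetilde Y$ the rule above extends, as $\chi_0(qz)\circ\pr\circ\nu$ or as $0$. By (F2), identity \eqref{thetaA} holds on $\widetilde Y$.

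Let $y_1,y_2$ be geometric points of $\widetilde Y$ with the same image in $\ov Y$. The left side of \eqref{thetaA} is defined on $\ov Y$. Hence $c=\Theta(y_1)-\Theta(y_2)$ satisfies $\Fr(c)=q^{n-2}c$. But $\Fr$ permutes the geometric points, and $q^{n-2}>1$. Comparing the largest absolute values of the coefficients gives $c=0$. So the sheaf map $g_*R\to\nu_*R$ defined by $\Theta$ takes values in $R$, and $\Theta$ descends to $\ov Y$.

We check \eqref{thetaB} at a general point. Each $L_0$ lies in exactly one canonical pair $[L_0,L_1]$. For $L\subseteq L_0\subseteq p^{-1}L$, this pair satisfies $L_1\subseteq p^{-1}L$ if and only if $\gr_1L_0=\gr_1L$. By Lemma~\ref{graded}, the terms of $\langle L,p^{-1}L\rangle(T)$ with this property add up to $T\chi_0(T)(T-z')$. Dividing by $T$ gives \eqref{thetaB}.
\end{proof}

\subsection{Partial Frobenius at auxiliary primes}\label{aux}
Let $w$ be a degree one prime of $E'$ over a prime $r\notin\Sigma^+$, with a chosen extension to $\ov\QQ$. Put $w'=\tau_2^{-1}(w)$ and $w''=\bar\tau_1^{-1}(w)$. These are good places over different places of $F$. On the special fiber at $w$, the groups $\cG_{w'}$ and $\cG_{w''}$ have height $n$ and dimension one. Modifying along their Frobenius isogenies defines commuting endomorphisms $\varphi'_w$ and $\varphi''_w$ of this special fiber.

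By smooth proper base change they act on the cohomology of $\gSh$, at every level that is hyperspecial at $r$. They commute with prime-to-$r$ Hecke correspondences and with $\TT$. On cohomology they satisfy
\begin{equation}\label{ES}
\chi_{w'}(\varphi'_w)=0,\qquad\chi_{w''}(\varphi''_w)=0,\qquad\Frob_w=\zeta_w\,\varphi'_w\varphi''_w,
\end{equation}
where $\zeta_w\in\TT$ is central. These are the Eichler--Shimura relations for partial Frobenius \cite{Wed00,Lee22}.

They also follow from the arguments above. The last relation is the decomposition of the Frobenius isogeny according to the places over $r$. A one-dimensional group over an algebraically closed field has finitely many subgroups of each order. So the Hecke correspondences at $w'$ and $w''$ are finite everywhere. At ordinary points, Lemma~\ref{graded} for the connected-\'etale filtration shows that $T-\varphi'_w$ divides $\chi_{w'}(T)$, and similarly for $w''$.

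\section{Ihara lemma}\label{S:ihara}

In this section we assume Hypothesis~\ref{hyp}(1) and (2). Let $K_m=K^\ell K_{\ell,m}$ for $m\geq0$, where the $K_{\ell,m}$ are open normal pro-$\ell$ subgroups of $K_\ell$ decreasing to $1$. Put $H_m=\rH^d(\gSh(K_m),\cO)_\fm$. By (1), $H$ and the $H_m$ are torsion-free, and their reductions are the cohomology groups with coefficients in $k$.

\subsection{Satake parameters in general position}
Fix finitely many good places $v$ over distinct places of $F$, and a nonzero element $\Delta\in\bigotimes_v\cH_v$. The next lemma is a limit multiplicity estimate in the style of \cite{DW78}.

\begin{lemma}\label{limit}
The kernel of $\Delta$ on $\rH^d(Sh(K_m)(\CC),\CC)$ has dimension $o([K:K_m])$.
\end{lemma}
\begin{proof}
The quotient $G(\QQ)\RR_{>0}\backslash G(\mathbb A)$ is compact, and finitely many archimedean representations $\pi_\infty$ contribute to Matsushima's formula. Choose a test function $h_\infty=h*h^*$ on $G(\RR)/\RR_{>0}$ with sufficiently large trace on each of them.

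Fix $0<c<\|\Delta\|_1^{-2}$, and put $\delta_a=(1-c\Delta^*\Delta)^a$, where $\Delta^*$ is the adjoint in the Hecke algebra. In every unitary representation $\delta_a$ is a positive operator, and it is the identity on spherical vectors killed by $\Delta$. So the dimension in question is at most the trace of the product of $h_\infty$, $\delta_a$ and the idempotent of $K_m$.

The kernel of this operator on the diagonal is a sum over $\gamma\in G(\QQ)$. On a compact fundamental set, only a finite set of $\gamma$ contributes, independently of $m$. For $\gamma\neq1$, the conjugates in question form a compact subset of $G(\QQ_\ell)-\{1\}$, which misses $K_{\ell,m}$ for large $m$. So for large $m$ the trace is $C\,\delta_a(1)\,[K:K_m]$, with $C$ independent of $a$ and $m$.

Finally, $\delta_a(1)$ is the integral of $(1-c|\widehat\Delta|^2)^a$ against the spherical Plancherel measure. This measure is absolutely continuous on a compact torus, and $\widehat\Delta$ is a nonzero Laurent polynomial. Hence $\delta_a(1)\to0$ as $a\to\infty$.
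\end{proof}

\begin{lemma}\label{quotient}
For large $m$, the trace map induces a surjection $H_m/\ker\Delta\to H/\lambda$.
\end{lemma}
\begin{proof}
By Hypothesis~\ref{hyp}(1) and the Hochschild--Serre spectral sequences in homology and cohomology, the trace $H_m/\lambda\to H/\lambda$ is surjective and the pullback $H_0/\lambda\to H_m/\lambda$ is injective.

Let $\Gamma=K_0/K_m$, an $\ell$-group. By Lemma~\ref{limit}, for large $m$ the image of $\ker\Delta$ in $H_m/\lambda$ is a $\Gamma$-submodule of dimension less than $|\Gamma|$. Every nonzero left ideal of $k[\Gamma]$ contains $\sum_{\gamma\in\Gamma}\gamma$, so this element kills the submodule. It acts as the trace to level $K_0$ followed by pullback. Hence the trace of $\ker\Delta$ vanishes in $H_0/\lambda$, and so in $H/\lambda$.
\end{proof}

\subsection{A criterion for generation}
Let $J=j_!\rH^d_c(\ov U,\cO)_\fm\subseteq H$. The kernel of $j_!$ is a quotient of $\rH^{d-1}(\ov Z,\cO)$ and has weights less than $d$. The module $H$ is torsion-free and pure of weight $d$. Since $\cB$ commutes with $\Fr$, its action descends to $J$. By (F4) it extends the action of $\cH$. The same holds at each level $K_m$.

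On $k^n\otimes k^n$ put $\phi_1=\bar\rho(\Frob_\fp)\otimes1$ and $\phi_2=1\otimes\bar\rho(\Frob_\fp)$.

\begin{proposition}\label{generate}
Let $b(z,z')$ be a Laurent polynomial with coefficients in $\cO\otimes\cH$, and let $\bar b$ be its reduction modulo $\fn$. Suppose that
\[
(\phi_1-\phi_2)\,\bar b(\phi_1,\phi_2)\neq0 .
\]
If a submodule $M\subseteq H$ contains $bJ$ and is stable under all $\varphi'_w$ and $\varphi''_w$, then $M=H$.
\end{proposition}
\begin{proof}
By Proposition~\ref{basic}, $\beta=b\circ(\Fr^*-q^{n-1})$ is an endomorphism of $H$ and of each $H_m$. It commutes with the trace maps, and $\beta H\subseteq M$.

Let $\bar\rho'$ and $\bar\rho''$ be the restrictions of $\bar\rho$ along $\tau_2$ and $\bar\tau_1$. Both are absolutely irreducible. Choose finitely many $w$ as in Subsection~\ref{aux}, over distinct rational primes, whose Frobenius elements generate the image of $\bar\rho'\times\bar\rho''$. Let $\cA$ be the free $\cO$-algebra on the symbols $\varphi'_w,\varphi''_w$, and let $\cA'=\cA\langle\beta\rangle$. For $\pi$ belonging to $\fm$, let $\cA'$ act on $V_\pi=\rho'_\pi\otimes\rho''_\pi$ by
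\begin{equation}\label{model}
\varphi'_w\mapsto\rho'_\pi(\Frob_w)\otimes1,\quad\varphi''_w\mapsto1\otimes\rho''_\pi(\Frob_w),\quad\beta\mapsto q^{n-1}(s_1s_2^{-1}-1)\,\pi(b)(s_1,s_2).
\end{equation}
Here $s_1=\rho'_\pi(\Frob_\wp)\otimes1$ and $s_2=1\otimes q^{n-1}\rho''_\pi(\Frob_\wp)^{-1}$, where $\wp$ is the chosen $p$-adic place of $E'$.

A tensor product of Galois-stable lattices is stable under $\cA'$, and its reduction $\ov V=\bar\rho'\otimes\bar\rho''$ is independent of $\pi$. By Burnside's theorem, $\ov V$ is absolutely irreducible over $\cA$. By (R1), and because a matrix is conjugate to its transpose, the reduction of $(s_1,s_2)$ is conjugate to $(\phi_1,\phi_2)$. So $\beta\ov V\neq0$.

We claim that every composition factor of the $\cA'$-module $H/\lambda$ is $\ov V$. Write $a_i$, $a'_j$ and $\alpha_i$ for the roots of $\chi_{w'}$, $\chi_{w''}$ and $\chi$, viewed as independent variables. Consider the sets of monomials
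\[
\Sigma_w=\{a_ia'_j\},\qquad\Sigma_\wp=\{q^{n-1}\}\cup\{q^{n-1}\alpha_i/\alpha_j:i\neq j\}.
\]
Let $e=(n^2)!$. Let $\Delta$ be the product of all $\sigma^e-\sigma'^e$, where $\sigma\neq\sigma'$ lie in the same one of these finitely many sets. By the Satake isomorphism, $\Delta$ is a nonzero Hecke operator. Choose $m$ as in Lemma~\ref{quotient}. Then $H_m/\ker\Delta$ is a lattice in the sum of the eigenspaces $H_m[\pi]\subseteq H_m\otimes\ov\QQ_\ell$ with $\pi(\Delta)\neq0$. Fix such a $\pi$, and specialize the variables accordingly.

By \eqref{ES}, $\varphi'_w$ and $\varphi''_w$ are simultaneously diagonalizable on $H_m[\pi]$, with pairs of eigenvalues $(a_i,a'_j)$. The products $a_ia'_j$ are distinct. So $\varphi'_w$ and $\varphi''_w$ are the polynomials in $\zeta_w^{-1}\Frob_w$ that interpolate $a_ia'_j\mapsto a_i$ and $a_ia'_j\mapsto a'_j$.

Similarly, by \eqref{factor}, $z$ and $z'$ are simultaneously diagonalizable on the $\pi$-part of the image of $j_!$, with pairs of eigenvalues $(\alpha_i,\alpha_j)$, $i\neq j$. So the eigenvalues of $\Fr^*=\zeta^{-1}\Frob_\wp$ on $H_m[\pi]$ lie in $\Sigma_\wp$. Moreover $\beta=g(\Fr^*)(\Fr^*-q^{n-1})$, where $g$ interpolates $q^{n-1}\alpha_i/\alpha_j\mapsto\pi(b)(\alpha_i,\alpha_j)$ for $i\neq j$.

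Thus $\cA'$ acts on $H_m[\pi]$ through a homomorphism $\cA'\to\ov\QQ_\ell[\Gamma_{E'}]$. We compute the resulting action on $V_\pi\otimes\eta_\pi$. There $\zeta_w^{-1}\Frob_w$ acts as $c\,\rho'_\pi(\Frob_w)\otimes\rho''_\pi(\Frob_w)$ for a scalar $c$. By (R2), $c\Sigma_w\subseteq\Sigma_w$. So $c$ permutes $\Sigma_w$ and $c^e=1$. Since $\pi(\Delta)\neq0$, this forces $c=1$. The same argument applies at $\wp$. The interpolation polynomials therefore give exactly the action \eqref{model}. The claim now follows from (R2), the Brauer--Nesbitt theorem and Lemma~\ref{quotient}.

Take a composition series $(\mathrm{Fil}_i)$ of $H/\lambda$ over $\cA'$, and let $\ov M$ be the image of $M$. The image of $\ov M\cap\mathrm{Fil}_i$ in $\mathrm{Fil}_i/\mathrm{Fil}_{i-1}\simeq\ov V$ is $\cA$-stable and contains $\beta\ov V\neq0$. So it is all of $\ov V$. Hence $\ov M=H/\lambda$, and $M=H$ by Nakayama's lemma.
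\end{proof}

\subsection{Proof of Theorem~\ref{ihara} in case (a)}
Identify $H^{\oplus n}$ with $H[T]/\chi(T)H[T]$. Up to units in each coordinate, $\psi$ becomes $\Psi(T)^*$. By the second identity of Lemma~\ref{hecke}, its image is a submodule over $(\cO\otimes\cH)[T]$. For $\alpha\in\cO$ lifting a root of $\bar\chi$, put
\[
M_\alpha=\fn H+\Psi(\alpha)^*\,\rH^d(\gSh(K^1_\fp),\cO)_\fm .
\]
By Nakayama's lemma it suffices to show that $M_\alpha=H$ for every such $\alpha$. Note that $M_\alpha$ is stable under all $\varphi'_w$ and $\varphi''_w$.

Write $\bar\chi=(T-\alpha)P(T)$. By the first identity of Lemma~\ref{hecke}, $\Psi(\alpha)^*\pr^*$ acts on $H/\fn H$ as $P(q\alpha)$. If $P(q\alpha)\neq0$, we are done. Otherwise $\bar\chi=(T-\alpha)(T-q\alpha)Q(T)$.

We use square brackets for divided differences, which are polynomials in all their arguments. By \eqref{factor}, $\chi(T)/(T-z)=\chi[T,z]$ and $\chi_0(T)=\chi[T,z,z']$. Put
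\[
b=\chi[\alpha,z]\,\chi[qz,z,z'].
\]
By \eqref{thetaB} and (F4), we have $\Psi(\alpha)^*\,\mathrm{sp}(\Theta^*x)=b\,j_!x$ for $x\in\rH^d_c(\ov U,\cO)_\fm$. So $bJ\subseteq M_\alpha$.

Now $\bar\chi[\alpha,\phi_1]=P(\phi_1)$, and $\phi_1P(\phi_1)=\alpha P(\phi_1)$ by the Cayley--Hamilton theorem. Also $\bar\chi[q\alpha,\alpha,T]=Q(T)$. Therefore
\[
(\phi_1-\phi_2)\,\bar b(\phi_1,\phi_2)=-P(\phi_1)\,(\phi_2-\alpha)Q(\phi_2)=-\mathrm{adj}\big(\alpha-\bar\rho(\Frob_\fp)\big)\otimes\mathrm{adj}\big(q\alpha-\bar\rho(\Frob_\fp)\big).
\]
By Hypothesis~\ref{hyp}(3) both matrices have corank one, so their adjugates are nonzero. Proposition~\ref{generate} gives $M_\alpha=H$.\qed

\subsection{Proof of Theorem~\ref{ihara} in case (b)}
If $n=2$ and $q\neq1$ in $k$, then Hypothesis~\ref{hyp}(3) is automatic. So let $[F:\QQ]=2$, $n=3$, and $q^2\neq1$ in $k$. Let $N\subseteq X$ be the closed locus where $\cG$ has no multiplicative part. It contains $Z$. Put $U_1=X-N$.

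\begin{lemma}\label{divisor}
The eigenvalues of $\Fr^*$ on $\rH^4(\ov N,k)$ lie in $\{q^2,q^3\}$.
\end{lemma}
\begin{proof}
Let $\mathcal D_1,\mathcal D_2$ be the reduced de Rham homology bundles at $\tau_1,\tau_2$. They have rank $3$, and their Hodge subbundles $\omega_1,\omega_2$ have ranks $1,2$. The maps $\sF:\mathcal D_i^{(p)}\to\mathcal D_{3-i}$ have kernels $\omega_i^{(p)}$. Let $l\subset\mathcal D_1$ be the line $\sF(\mathcal D_2^{(p)})$. Then $N$ is the locus where $\sF$ is nilpotent, that is, where $\sF(l^{(p)})\subseteq\omega_2$.

Let $\widetilde N$ classify points of $X$ with a rank two subbundle $\mathcal P\subset\mathcal D_1$ that contains $l$ and $\omega_1$ and satisfies $\sF(\mathcal P^{(p)})\subseteq\omega_2$; compare \cite[Section 6]{Tao24}. Along a square-zero thickening, the lines $l$ and $\sF(\mathcal P^{(p)})$ lift canonically. To lift a point, one chooses $\mathcal P\supset l$, then $\omega_1\subset\mathcal P$, and $\omega_2\supset\sF(\mathcal P^{(p)})$. So $\widetilde N$ is smooth and projective of dimension $3$.

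The fibers of $\widetilde N\to N$ are single points, except where $l=\omega_1$ and $\sF(\mathcal D_1^{(p)})=\omega_2$. There the fiber is $\mathbb P^1$ and both lattices in \eqref{pairs} are $\Phi$-stable. These are finitely many points of $\ov Z$, each fixed by $\Fr$. In particular $N$ and $\widetilde N$ have the same geometric $\rH^4$.

By the proof of Proposition~\ref{finite}, $N-Z$ is the locus where $\cG$ has an \'etale part and no multiplicative part, and $\cG$ has a single geometric isomorphism class there. So $N-Z$ is an Ekedahl--Oort stratum. These are affine on a proper Shimura variety \cite{Box15}. Let $\partial$ be the preimage of $\ov Z$ in the geometric fiber of $\widetilde N$. By Artin vanishing and Poincar\'e duality, $\rH^4(\ov N,k)$ is a quotient of $\rH^2(\partial,k)^\vee(-3)$.

The varieties $Z_{\Lambda,a}$ map injectively to $\ov Z$ \cite[Proposition 4.14]{HTX17}. By the proof of Proposition~\ref{basic}, $\partial$ is therefore stratified, up to universal homeomorphism, by projective lines and Drinfeld spaces of dimension at most $2$, all defined over $\FF_q$. On $\rH^2_c$, Frobenius acts by $q$ for the curves. It acts by $1$ for the surfaces, which are complements of arrangements of rational lines in $\mathbb P^2$. The lemma follows.
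\end{proof}

By case (a) we may assume that the roots of $\bar\chi$ are $(\alpha,q\alpha,q\alpha)$ or $(\alpha,\alpha,q\alpha)$. Since $F$ is quadratic, we may replace $(\tau_1,\tau_2,\fp)$ by $(\bar\tau_2,\bar\tau_1,\bar\fp)$. This dualizes lattices and exchanges the two cases. It replaces $e_i$ by $e_{n-1-i}$ up to a central operator, so it does not affect the surjectivity of $\psi$. We may thus assume that $\alpha$ is the simple root. As $q^2\neq1$, the first step of case (a) gives $M_{q\alpha}=H$. It remains to treat $M_\alpha$.

Over $U_1$ the multiplicative part of $\cG$ has constant height. So the locus where the universal isogeny has multiplicative kernel is open and closed in $\pr^{-1}(\ov U_1)$. Let $\Theta_1:\pr^{-1}(\ov U_1)\rightsquigarrow\ov U_1$ be $\pr$ on this locus and $0$ elsewhere. The proof of \eqref{thetaB} gives $\Theta_1\circ\Psi(T)=\chi[T,z]$ on $\ov U_1$. Hence $M_\alpha\supseteq\chi[\alpha,z]J_1$, where $J_1\subseteq J$ is the image of $\rH^4_c(\ov U_1,\cO)_\fm$.

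By Lemma~\ref{divisor} there is a monic $g\in\cO[T]$, whose roots are congruent to $q^2$ or $q^3$, such that $g(\Fr^*)$ kills $\rH^4(\ov N,\cO)$. Then $g(\Fr^*)H\subseteq J_1$. So $bJ\subseteq M_\alpha$ for $b=\chi[\alpha,z]\,g(q^2z/z')$. On a vector where $\phi_1=\alpha$ and $\phi_2=q\alpha$, the operator $(\phi_1-\phi_2)\bar b(\phi_1,\phi_2)$ acts by $(1-q)\alpha\,P(\alpha)\,\bar g(q)\neq0$. Proposition~\ref{generate} gives $M_\alpha=H$.\qed

\section{Arithmetic level raising theorem}\label{S:alr}

\begin{proof}[Proof of Theorem~\ref{reduction}]
Put $h=e_{0*}\xi$. By Proposition~\ref{chow} and excision, it suffices to show that the class of $h$ restricts to zero in $\rH^{2n-1}(U,\cO(n))$. This holds if $h|_{\ov U}$ vanishes in the Frobenius coinvariants of $\rH^d(\ov U,\cO(n))$.

Let $\cO^\vee=\cO[1/\ell]/\cO$. Since $d-n=n-2$, Poincar\'e duality identifies the dual of these coinvariants with
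\[
\{x\in\rH^d_c(\ov U,\cO^\vee)\ :\ \Fr^*x=q^{n-2}x\}.
\]
Take such an $x$, and put $x_i=j_!(z^*)^ix$. The right side of \eqref{thetaA} kills $x$, because $\epsilon$ commutes with $\Fr$. Applying $\mathrm{sp}$ gives
\[
\sum_{i=0}^{n-1}\mu_{n-1-i}\,e_i^*x_i=0\qquad\text{in }\rH^d(\gSh(K^1_\fp),\cO^\vee).
\]
Pair this with $\xi$. Since $e_{i*}\xi=0$ for $i\geq1$, we get $\mu_{n-1}\langle h,j_!x\rangle=0$. As $\mu_{n-1}$ is a unit, $h|_{\ov U}$ is orthogonal to every such $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $h\in H(n)$. By Theorem~\ref{ihara} there is $\xi$ with $\psi(\xi)=(h,0,\dots,0)$. By Theorem~\ref{reduction}, the class of $h$ comes from $\Ch^1(Z,1,\cO)$, and hence from its localization at $\fm$. So \eqref{LR} is surjective for $\Lambda=\cO$. The target for $\cO/\lambda^m$ is a quotient of the target for $\cO$, by Hypothesis~\ref{hyp}(1). This gives the other coefficients.

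Suppose finally that $\zeta$ acts trivially on $H/\lambda$. As $K$ is neat, the finite group $\langle\zeta\rangle$ acts freely on $\gSh$. By Hypothesis~\ref{hyp}(1), the nonzero module $H/\lambda$ is then projective over $k[\langle\zeta\rangle]$. So the order of $\zeta$ is prime to $\ell$. Since $\zeta-1\in\fm$, the operator $\zeta$ is trivial on both $H$ and $\rH^d(\ov U,\cO)_\fm$, and the Frobenius actions of $X$ and $\Sh_{1,n-1}$ agree on these groups. We have shown that $H(n)\to\rH^d(\ov U,\cO(n))_\fm$ is zero on coinvariants. Proposition~\ref{chow} for $\Sh_{1,n-1}$ completes the proof.
\end{proof}

\begin{thebibliography}{LTXZZ}
\bibitem[Blo94]{Blo94} S. Bloch, \emph{The moving lemma for higher Chow groups}, J. Algebraic Geom. 3 (1994).
\bibitem[Box15]{Box15} G. Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, thesis, Harvard University, 2015.
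\bibitem[Boy19]{Boy19} P. Boyer, \emph{Galois $\ov\FF_l$-monodromy, level fixing and Ihara's lemma}, arXiv:1908.07073.
\bibitem[BW06]{BW06} O. B\"ultel and T. Wedhorn, \emph{Congruence relations for Shimura varieties associated to some unitary groups}, J. Inst. Math. Jussieu 5 (2006).
\bibitem[CH13]{CH13} G. Chenevier and M. Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. 1 (2013).
\bibitem[CL99]{CL99} L. Clozel and J.-P. Labesse, \emph{Changement de base pour les repr\'esentations cohomologiques de certains groupes unitaires}, Appendix A in Ast\'erisque 257 (1999).
\bibitem[CS17]{CS17} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem[DW78]{DW78} D. DeGeorge and N. Wallach, \emph{Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$}, Ann. of Math. 107 (1978).
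\bibitem[HT01]{HT01} M. Harris and R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, 2001.
\bibitem[HTX17]{HTX17} D. Helm, Y. Tian and L. Xiao, \emph{Tate cycles on some unitary Shimura varieties mod $p$}, Algebra Number Theory 11 (2017).
\bibitem[Kat79]{Kat79} N. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).
\bibitem[Kot92a]{Kot92a} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).
\bibitem[Kot92b]{Kot92b} R. Kottwitz, \emph{On the $\lambda$-adic representations associated to some simple Shimura varieties}, Invent. Math. 108 (1992).
\bibitem[Lee22]{Lee22} S. Y. Lee, \emph{Semisimplicity of \'etale cohomology of certain Shimura varieties}, arXiv:2206.07283.
\bibitem[LT20]{LT20} Y. Liu and Y. Tian, \emph{Supersingular locus of Hilbert modular varieties, arithmetic level raising and Selmer groups}, Algebra Number Theory 14 (2020).
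\bibitem[LTXZZ]{LTXZZ} Y. Liu, Y. Tian, L. Xiao, W. Zhang and X. Zhu, \emph{On the Beilinson--Bloch--Kato conjecture for Rankin--Selberg motives}, Invent. Math. 228 (2022).
\bibitem[Moo04]{Moo04} B. Moonen, \emph{Serre--Tate theory for moduli spaces of PEL type}, Ann. Sci. \'Ec. Norm. Sup\'er. 37 (2004).
\bibitem[Nek18]{Nek18} J. Nekov\'a\v r, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem[NS16]{NS16} J. Nekov\'a\v r and A. Scholl, \emph{Introduction to plectic cohomology}, Contemp. Math. 664 (2016).
\bibitem[Rib90]{Rib90} K. Ribet, \emph{Raising the levels of modular representations}, S\'eminaire de Th\'eorie des Nombres, Paris 1987--88, Progr. Math. 81, 1990.
\bibitem[SGA4]{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Tome 3, Lecture Notes in Math. 305, 1973.
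\bibitem[Tao24]{Tao24} Z. Tao, \emph{Arithmetic level raising theorem for some unitary Shimura varieties mod $p$}, arXiv:2412.03519.
\bibitem[Tao26]{Tao26} Z. Tao, \emph{Arithmetic level raising theorem for some unitary Shimura varieties mod $p$ II}, arXiv:2612.13891.
\bibitem[Wed99]{Wed99} T. Wedhorn, \emph{Ordinariness in good reductions of Shimura varieties of PEL-type}, Ann. Sci. \'Ec. Norm. Sup\'er. 32 (1999).
\bibitem[Wed00]{Wed00} T. Wedhorn, \emph{Congruence relations on some Shimura varieties}, J. Reine Angew. Math. 524 (2000).
\bibitem[Yan25]{Yan25} X. Yang, \emph{On Ihara's lemma for definite unitary groups}, arXiv:2504.07504.
\bibitem[YZ25]{YZ25} X. Yang and X. Zhu, \emph{On the generic part of the cohomology of Shimura varieties of abelian type}, preprint, 2025.
\bibitem[Zho23]{Zho23} R. Zhou, \emph{Motivic cohomology of quaternionic Shimura varieties and level raising}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).
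\bibitem[Zhu25]{Zhu25} X. Zhu, \emph{Tame categorical local Langlands correspondence}, arXiv:2504.07482.
\end{thebibliography}

\end{document}
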